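\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Cst}{\mathrm C^*}
\newcommand{\E}{\mathcal E}
\newcommand{\ub}{\mathrm{ub}}
\newcommand{\red}{\mathrm r}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inpro}[2]{\langle#1,#2\rangle}

\title[The minimal exact Morita compatible crossed product]{The minimal exact Morita compatible crossed product and its group $C^*$-algebra}
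\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a second countable locally compact group. Baum, Guentner and Willett reformulate the Baum--Connes conjecture using the smallest exact and Morita compatible crossed product $\rtimes_\E$. We compute this functor: for separable $A$, the algebra $A\rtimes_\E G$ is the closure of $C_c(G,A)$ in the full crossed product of $A\otimes C_\ub(G)$. We then construct a finitely generated torsion-free group $\Lambda$ such that $\Cst_\E(G)\neq\Cst_\red(G)$ for every countable group $G$ containing $\Lambda$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A \emph{crossed product functor} $\mu$ for a locally compact group $G$ assigns to each $G$-$\Cst$-algebra $A$ a completion $A\rtimes_\mu G$ of $C_c(G,A)$ which lies between the full and the reduced crossed product. Among the functors which are exact and Morita compatible there is a smallest one, denoted by $\rtimes_\E$ (\cite{BGW}). Let $C_\ub(G)$ be the algebra of bounded continuous functions on $G$ whose left translates vary continuously in norm. For second countable $G$ and separable $A$ we show that
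\[
A\rtimes_\E G=\overline{C_c(G,A)}\subseteq\bigl(A\otimes C_\ub(G)\bigr)\rtimes_{\max}G
\]
(Theorem~\ref{thm:formula}). Using this formula, we find discrete groups for which $\Cst_\E(G)=\C\rtimes_\E G$ is strictly larger than $\Cst_\red(G)$ (Theorem~\ref{thm:group}).

The counterexamples of Higson, Lafforgue and Skandalis to the Baum--Connes conjecture with coefficients (\cite{HLS}) come from the failure of exactness of the reduced crossed product. For this reason Baum, Guentner and Willett restate the conjecture with $\rtimes_\E$ in its place. They obtain $\rtimes_\E$ as an infimum over a family of functors, and this leaves two questions; see \cite[Section 8]{BGW}. Which algebra is $A\rtimes_\E G$ when $G$ is not exact? And is $\Cst_\E(G)$ always $\Cst_\red(G)$, so that the old and the new conjecture concern the same algebra when the coefficients are trivial?

The right-hand side of our formula belongs to a family of exact and Morita compatible functors constructed in \cite[Section 5]{BGW}. Hence it was known to be an upper bound for $\rtimes_\E$. What we add is the lower bound. Buss, Echterhoff and Willett relate Morita compatibility to functoriality for correspondences in \cite{BEW1}. In \cite{BEW2} they stated that the smallest exact functor is automatically Morita compatible, which would answer the second question positively, but they later reported gaps in an erratum. Theorem~\ref{thm:group} answers the second question negatively and shows that this statement is false. The maximal and reduced uniform Roe algebras, which for a discrete group are the two crossed products of $\ell^\infty(G)$, are compared in \cite{DT}. A difference between those two algebras does not settle our question, since we need the difference to be visible on the group algebra itself.

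One step of our method is related to Holkar's topological correspondences (\cite{Holkar}). There a space with quasi-invariant measures is made into a correspondence between full groupoid $\Cst$-algebras, by scaling the left action with the square root of the Radon--Nikodym derivative, called the \emph{adjoining function}. We use the same scaling for a single measure, where it gives the Koopman representation. A covariant representation of $A\otimes C_\ub(G)$ is split into two correspondences. The first is an equivariant Hilbert module, and Morita compatibility controls it. The second goes from the spectrum of $C_\ub(G)$ to a point, and it is given by a quasi-invariant measure and its adjoining function. The main step is that this second factor is always weakly contained in the regular representation, so that exactness controls it.

The first factor, however, can destroy weak containment. To see this in a group algebra, we put signs on graphs of large girth and build the signs into the generators of one of Osajda's groups $\Gamma$ (\cite{Osajda}). The signs make a certain element of $\Cst_\red(\Z\wr\Gamma)$ small. In the limit the graphs are trees, and a line bundle cancels the signs.

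Several tools are borrowed. Lemma~\ref{lem:day} is a version of Day's convexity argument (\cite{Day}). Square roots of measures are applied to weak containment problems in \cite{Matsumura,BEW4}. Lifting a von Neumann algebra to strongly convergent sequences, as in Proposition~\ref{prop:exact}, is a familiar device in the theory of exactness. Proposition~\ref{prop:induce} is essentially known (\cite{BEW1}) and rests on the stabilisation trick of \cite{MP}. Trees as limits of graphs of large girth are used in a related way in \cite{WY,BGW}, and the use of lamps to select subgraphs of a Cayley graph is familiar from the Atiyah problem (\cite{Austin}).

Our results concern the algebras. We do not decide whether $\Cst_\E(G)\to\Cst_\red(G)$ can fail to induce an isomorphism in $K$-theory.
\smallskip

The article is arranged as follows.

\paragraph{Section 1 (Preliminaries):} We fix the notation and state the published results on graphs and small cancellation that we need.
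\smallskip

\paragraph{Section 2 (The minimal crossed product):} We treat the two correspondences one after the other, and then prove the formula for $\rtimes_\E$.
\smallskip

\paragraph{Section 3 (The group algebra):} We construct $\Lambda$ and an element of $\Cst(\Lambda)$ whose norms in $\Cst_\E$ and $\Cst_\red$ differ.
\smallskip

\paragraph{Section 4 (Examples):} We apply the two theorems to other crossed product functors and to finitely presented groups.

\section{Preliminaries}

\subsection{Crossed product functors}

The group $G$ is second countable, locally compact and Hausdorff, and $\lambda$ is its left regular representation. A \emph{$G$-algebra} is a $\Cst$-algebra with a pointwise norm continuous action of $G$. We write $A\rtimes G$ for the full crossed product. A \emph{crossed product functor} $\mu$ consists of $\Cst$-norms $\norm{\cdot}_\mu$ on the algebras $C_c(G,A)$, between the reduced and the full norm, for which the maps induced by equivariant $*$-homomorphisms are contractive. A covariant representation $(\pi,U)$, possibly degenerate, is \emph{$\mu$-continuous} if its integrated form $\pi\rtimes U$ is contractive for $\norm{\cdot}_\mu$.

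Let $\mathcal H=L^2(G)\otimes\ell^2(\mathbb N)$ and $\tilde\lambda=\lambda\otimes1$. Let $\K$ be the algebra of compact operators on $\mathcal H$ with the action $\operatorname{Ad}\tilde\lambda$. The untwisting isomorphism $(A\otimes\K)\rtimes G\to(A\rtimes G)\otimes\K$ carries $(\pi\otimes\id)\rtimes(U\otimes\tilde\lambda)$ to $(\pi\rtimes U)\otimes\id$.

\begin{definition}[\cite{BGW}]
The functor $\mu$ is \emph{exact} if it preserves short exact sequences of $G$-algebras. It is \emph{Morita compatible} if for every $A$ the untwisting isomorphism descends to an isomorphism $(A\otimes\K)\rtimes_\mu G\to(A\rtimes_\mu G)\otimes\K$.
\end{definition}

Thus for a Morita compatible functor
\begin{equation}\label{eq:morita}
(\pi,U)\text{ is $\mu$-continuous}\iff(\pi\otimes\id,U\otimes\tilde\lambda)\text{ is $\mu$-continuous}.
\end{equation}

Put $D=C_\ub(G)$, with the action $(gf)(x)=f(g^{-1}x)$. Let $A\rtimes_\ub G$ be the closure of $C_c(G,A\otimes1)$ in $(A\otimes D)\rtimes G$. This is a crossed product functor, because $A\rtimes_\red G$ embeds in $(A\otimes D)\rtimes_\red G$.

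\begin{lemma}[{\cite[Section 5]{BGW}}]\label{lem:ub}
The functor $\rtimes_\ub$ is exact and Morita compatible.
\end{lemma}
\begin{proof}
Let $I\subseteq A$ be an invariant ideal. The functor $A\mapsto(A\otimes D)\rtimes G$ is exact, so $I\rtimes_\ub G$ embeds in $A\rtimes_\ub G$. If $x\in A\rtimes_\ub G$ vanishes in $(A/I)\rtimes_\ub G$, then $x\in(I\otimes D)\rtimes G$. Hence $x=\lim e_ix$ for an approximate unit $(e_i)$ of $I$, and $e_ix\in I\rtimes_\ub G$. This proves exactness. The untwisting isomorphism for $A\otimes D$ restricts to the required one for $A$.
\end{proof}

We use two standard facts about full crossed products by a discrete group $G$ (see \cite[Section 4.1]{BO} and \cite{BEW1}). An equivariant unital completely positive map $P\colon A\to B$ induces a contraction $A\rtimes G\to B\rtimes G$ with $au_g\mapsto P(a)u_g$. For a subgroup $H\subseteq G$, the map $A\rtimes H\to A\rtimes G$ is isometric.

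\subsection{Quasi-invariant measures and correspondences}

Let $X$ be a compact $G$-space and $m$ a Radon probability measure on $X$. We identify $L^1(X,m)$ with the space of finite measures that are absolutely continuous with respect to $m$. We call $m$ \emph{admissible} if it is quasi-invariant and $g\mapsto g\alpha$ is norm continuous for every $\alpha\in L^1(X,m)$. For $\alpha\geq0$, let $\sqrt\alpha\in L^2(X,m)$ be the square root of its density. Then
\begin{equation}\label{eq:sqrt}
\norm{\sqrt\alpha-\sqrt\beta}^2\leq\norm{\alpha-\beta}.
\end{equation}
For admissible $m$, put $\Delta(g,\cdot)=\mathrm d(gm)/\mathrm dm$ and
\begin{equation}\label{eq:kappa}
(\kappa_g\xi)(x)=\xi(g^{-1}x)\,\Delta(g,x)^{1/2},\qquad\xi\in L^2(X,m).
\end{equation}
Then $\kappa_g\sqrt\alpha=\sqrt{g\alpha}$, so $\kappa$ is a strongly continuous unitary representation by~\eqref{eq:sqrt}. It is covariant with the multiplication representation $\theta$ of $L^\infty(X,m)$. The same notation applies to $G$ with its Haar measure, where $\lambda_g\sqrt\nu=\sqrt{g\nu}$.

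\begin{remark}
If $\Delta$ is continuous, then $(X,m)$ is a topological correspondence from the groupoid $G\ltimes X$ to a point in the sense of \cite{Holkar}. Up to conventions, $\Delta$ is its adjoining function and \eqref{eq:kappa} is its left action. We have to allow measurable $\Delta$.
\end{remark}

An \emph{equivariant correspondence} from $A$ to $B$ is a Hilbert $B$-module $E$ with a continuous compatible $G$-action and an equivariant $*$-homomorphism from $A$ to the adjointable operators on $E$. We allow this homomorphism to be degenerate. A non-degenerate covariant representation $(\theta,V)$ of $B$ on $H_0$ \emph{induces} the covariant representation $(a\mapsto a\otimes1,\ g\mapsto g\otimes V_g)$ of $A$ on $E\otimes_BH_0$.

\subsection{Graphs and small cancellation}\label{sec:graphs}

Let $S$ be a finite set and $S^\pm=S\sqcup S^{-1}$. A \emph{labelling} of a graph assigns letters of $S^\pm$ to the oriented edges, with inverse letters on opposite edges. It is \emph{reduced} if the edges leaving a vertex have distinct labels. Put $d=102$. We need the following results.

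\begin{enumerate}[label=(G\arabic*)]
\item\label{it:lps} There are finite, connected, bipartite, $d$-regular graphs $\Theta_n$ whose girths $\gamma_n$ tend to infinity and whose diameters are at most a constant times $\gamma_n$. One may take the bipartite graphs $X^{101,q}$ of \cite{LPS}.
\item\label{it:mss} The edges of a finite $d$-regular graph can be given signs so that all eigenvalues of the signed adjacency matrix are at most $2\sqrt{d-1}$ (\cite{MSS}).
\item\label{it:osajda} After passing to a subsequence, with $\gamma_n\geq12$, the graphs in~\ref{it:lps} have a reduced labelling by a finite set with the following property. The label of a non-backtracking path of length at least $\gamma_n/6$ in $\Theta_n$ is the label of no other path in $\bigsqcup_k\Theta_k$ (\cite[Theorem 2.7]{Osajda}).
\end{enumerate}

Given any labelling as in~\ref{it:osajda}, let $\Gamma$ be the group generated by $S$ with the labels of all closed paths as relators. Its Cayley graph has an edge labelled $s$ from $g$ to $gs$.

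\begin{enumerate}[resume,label=(G\arabic*)]
\item\label{it:embed} The group $\Gamma$ is torsion-free (\cite[Theorem 2.18]{Gruber}). Every label-preserving map from $\Theta_n$ to the Cayley graph is an isometric embedding (\cite[Lemma 2.15]{GS}). We call its image a \emph{copy} of $\Theta_n$.
\item\label{it:bigon} Two geodesics of the Cayley graph which meet exactly in their two endpoints bound a disc diagram with the following properties. Each face is labelled by a simple closed path of some $\Theta_n$. Each interior arc is shorter than one sixth of the perimeter of the adjacent faces. Either there is a single face, or each of the two endpoints lies inside the exterior arc of its own face, whose boundary consists of this arc and one interior arc. This is Strebel's classification of bigons; see \cite[Lemma 2.4 and Theorem 2.12]{GS}.
\end{enumerate}

\section{The minimal crossed product}

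In this section $X$ is the spectrum of $D=C_\ub(G)$. Both $L^1(G)$ and $L^1(X,m)$ are isometrically contained in $D^*$. The group $G$ and the algebra $D$ act on $D^*$ by $(g\alpha)(f)=\alpha(g^{-1}f)$ and $(w\alpha)(f)=\alpha(wf)$. For $\psi\in C_c(G)$ put $\psi*\alpha=\int\psi(g)\,g\alpha\dd g$. These three operations are weak$^*$ continuous in $\alpha$.

\subsection{The second factor---the adjoining function}

We want to approximate a measure $\varphi$ on $X$ by densities $\nu$ on $G$. Weak$^*$ approximation is not enough, because square roots are not weak$^*$ continuous. The adjoining function has to be approximated too. The first lemma says that this suffices, and the second one says that it can be done.

\begin{lemma}\label{lem:affinity}
Let $\alpha$ and $\beta$ be probability measures on the same space, and let $0\leq w\leq1$ and $|f|\leq1$ be measurable functions. If $\norm{\alpha-w(\alpha+\beta)}\leq\delta$, then
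\[
\Bigl|\inpro{\sqrt\alpha}{f\sqrt\beta}-(\alpha+\beta)\bigl(f\sqrt{w(1-w)}\bigr)\Bigr|\leq3\sqrt\delta .
\]
\end{lemma}
\begin{proof}
Put $\sigma=\alpha+\beta$. Then $\beta-(1-w)\sigma=-(\alpha-w\sigma)$. By~\eqref{eq:sqrt}, the vectors $\sqrt\alpha$ and $\sqrt\beta$ are within $\sqrt\delta$ of $\sqrt{w\sigma}$ and $\sqrt{(1-w)\sigma}$, respectively. The claim follows since $\norm{\sqrt\beta}=1$ and $\norm{\sqrt{w\sigma}}\leq\sqrt2$.
\end{proof}

Fix a probability density $\psi\in C_c(G)$. Let $Q_\psi$ be the convex set of all $\psi*\nu_0$, where $\nu_0\in L^1(G)$ is a probability density. The probability densities are weak$^*$ dense in the state space of $D$. So for every state $\varphi_0$, the state $\psi*\varphi_0$ lies in the weak$^*$ closure of $Q_\psi$. Every $\alpha$ in this closure satisfies
\begin{equation}\label{eq:equi}
\norm{g\alpha-g'\alpha}\leq\norm{g\psi-g'\psi}_1\qquad(g,g'\in G).
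\end{equation}

\begin{lemma}\label{lem:day}
Let $\varphi$ lie in the weak$^*$ closure of $Q_\psi$. For $j=1,\dots,n$ let $g_j\in G$ and $w_j,h_j\in D$ with $0\leq w_j\leq1$, and put $S_j\alpha=\alpha-w_j(\alpha+g_j\alpha)$. If $\norm{S_j\varphi}<\epsilon$ for all $j$, then there is $\nu\in Q_\psi$ with
\[
\norm{S_j\nu}<2\epsilon\quad\text{and}\quad|\nu(h_j)-\varphi(h_j)|<\epsilon\qquad\text{for all }j.
\]
\end{lemma}
\begin{proof}
For $u\in G$ and $\nu\in Q_\psi$, Inequality~\eqref{eq:equi} gives
\[
\norm{uS_j\nu-S_j\nu}\leq2\norm{uw_j-w_j}+\norm{u\psi-\psi}_1+\norm{ug_j\psi-g_j\psi}_1 .
\]
Hence there is a probability density $\chi\in C_c(G)$, supported near the identity, with $\norm{\chi*S_j\nu-S_j\nu}<\epsilon$ for all $j$ and all $\nu\in Q_\psi$. Give $L^1(G)^n\oplus\C^n$ the maximum norm. It is enough to show that the convex set
\[
\bigl\{\bigl((\chi*S_j\nu)_j,\ (\nu(h_j)-\varphi(h_j))_j\bigr):\nu\in Q_\psi\bigr\}
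\]
meets the open ball of radius $\epsilon$ about $0$.

Suppose it does not. The Hahn--Banach theorem gives $k_j\in L^\infty(G)$ and $t_j\in\C$ with $\sum_j\norm{k_j}_\infty+\sum_j|t_j|=1$ such that
\[
\operatorname{Re}\sum_j\Bigl((S_j\nu)(k_j')+t_j\bigl(\nu(h_j)-\varphi(h_j)\bigr)\Bigr)\geq\epsilon\qquad(\nu\in Q_\psi),
\]
where $k_j'(x)=\int\chi(u)k_j(ux)\dd u$. The function $k_j'$ belongs to $D$, and its norm is at most $\norm{k_j}_\infty$. So the left-hand side is weak$^*$ continuous in $\nu\in D^*$, and the inequality also holds for $\nu=\varphi$. There the left-hand side is at most $\max_j\norm{S_j\varphi}<\epsilon$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:tempered}
For every admissible measure $m$ on $X$, the covariant representation $(\theta|_D,\kappa)$ of $D$ is continuous for the reduced norm.
\end{proposition}
\begin{proof}
Let $\varphi=\psi*\varphi_0$, where $\varphi_0\in L^1(X,m)$ is a probability measure and $\psi$ is as above. By admissibility and~\eqref{eq:sqrt}, the vectors $\sqrt\varphi$ obtained in this way span a dense subspace of $L^2(X,m)$. Hence it suffices to show that the vector state of each $\sqrt\varphi$ is continuous for the reduced norm.

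For $\alpha=\varphi$ or $\alpha\in Q_\psi$, and $F\in C_c(G,D)$, put
\[
\omega_\alpha(F)=\int_G\inpro{\sqrt\alpha}{F(g)\sqrt{g\alpha}}\dd g .
\]
Then $\omega_\varphi$ is the vector state in question. For $\nu\in Q_\psi$, the functional $\omega_\nu$ is a vector state of the representation of $D\rtimes G$ on $L^2(G)$. This is the regular representation induced from evaluation at the identity, so $|\omega_\nu(F)|\leq\norm F_\red$. We show that $\omega_\varphi(F)$ is a limit of numbers $\omega_\nu(F)$.

By~\eqref{eq:sqrt} and~\eqref{eq:equi}, the integrands are equicontinuous in $g$ as $\alpha$ varies, and they are supported in one compact set. So it is enough to approximate them at finitely many points $g_1,\dots,g_n$. Put $f_j=F(g_j)$. We may assume $\norm{f_j}\leq1$.

Let $\epsilon>0$. The derivative $\mathrm d\varphi/\mathrm d(\varphi+g_j\varphi)$ takes values in $[0,1]$. Approximate it in $L^1(\varphi+g_j\varphi)$ by a function $w_j\in C(X)=D$ with $0\leq w_j\leq1$, so that $\norm{S_j\varphi}<\epsilon$. Put
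\[
l_j=f_j\sqrt{w_j(1-w_j)},\qquad h_j=l_j+g_j^{-1}l_j ,
\]
and let $\nu$ be given by Lemma~\ref{lem:day}. For both $\alpha=\varphi$ and $\alpha=\nu$, Lemma~\ref{lem:affinity} shows that $\inpro{\sqrt\alpha}{f_j\sqrt{g_j\alpha}}$ is within $3\sqrt{2\epsilon}$ of $(\alpha+g_j\alpha)(l_j)=\alpha(h_j)$. Therefore the two integrands differ at $g_j$ by at most $6\sqrt{2\epsilon}+\epsilon$.
\end{proof}

Exactness allows us to pass from continuous to measurable functions on $X$.

\begin{proposition}\label{prop:exact}
Let $\mu$ be exact and $m$ admissible. Let $B\subseteq L^\infty(X,m)$ be a separable, unital, invariant $\Cst$-subalgebra on which the action is norm continuous. Then $(\theta|_B,\kappa)$ is $\mu$-continuous.
\end{proposition}
\begin{proof}
Let $\mathcal A$ be the set of bounded sequences $f=(f_n)$ in $D$ such that $g\mapsto gf$ is continuous for the supremum norm and $\theta(f_n)$ converges strongly to $\theta(b)$ for some $b\in B$. Write $b=q(f)$. Then $\mathcal A$ is a $G$-algebra and $q\colon\mathcal A\to B$ is an equivariant $*$-homomorphism.

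We check that $q$ is onto. Let $b\in B$. Choose a bounded sequence $(f_n)$ in $C(X)$ which converges to $b$ in $L^2(X,m)$. Then $\theta(f_n)\to\theta(b)$ strongly. For $\psi\in C_c(G)$, dominated convergence shows that $(\psi*f_n)_n$ belongs to $\mathcal A$ and is mapped to $\psi*b$. The elements $\psi*b$ are dense in $B$, so $q$ is onto. Now replace $\mathcal A$ by a separable invariant subalgebra which is still mapped onto $B$.

Let $F\in C_c(G,\mathcal A)$ have coordinates $F_n\in C_c(G,D)$. Again by dominated convergence, $((\theta\circ q)\rtimes\kappa)(F)$ is the strong limit of $(\theta\rtimes\kappa)(F_n)$. By Proposition~\ref{prop:tempered}, these operators have norm at most $\norm{F_n}_\red\leq\norm F_\red\leq\norm F_\mu$. Thus we get a representation of $\mathcal A\rtimes_\mu G$. It vanishes on $(\ker q)\rtimes_\mu G$, and by exactness it descends to $B\rtimes_\mu G$.
\end{proof}

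\subsection{The first factor---induction along a Hilbert module}

\begin{proposition}\label{prop:induce}
Let $\mu$ be exact and Morita compatible. Let $A$ and $B$ be separable $G$-algebras and $E$ a separable equivariant correspondence from $A$ to $B$. If a non-degenerate covariant representation $(\theta,V)$ of $B$ is $\mu$-continuous, then so is the induced representation $(\pi,U)$ of $A$.
\end{proposition}
\begin{proof}
Kasparov's stabilisation theorem (\cite{Kasparov}) gives an adjointable isometry $W_0\colon E\to B\otimes\ell^2(\mathbb N)$. For $\xi\in C_c(G,E)$ put
\[
(W\xi)(g)=g\cdot W_0\bigl(g^{-1}\cdot\xi(g)\bigr).
\]
This defines an isometry $E\otimes L^2(G)\to B\otimes\ell^2(\mathbb N)\otimes L^2(G)$. Its adjoint is given by the same formula with $W_0^*$. It commutes with the diagonal actions $(h\xi)(g)=h\cdot\xi(h^{-1}g)$. After tensoring with $\ell^2(\mathbb N)$, we obtain an equivariant adjointable isometry $W\colon E\otimes\mathcal H\to B\otimes\mathcal H$.

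The formula $\Phi(x)=WxW^*$ defines an equivariant $*$-homomorphism from $A\otimes\K$ to the multiplier algebra of $B\otimes\K$. The sum $C=\Phi(A\otimes\K)+B\otimes\K$ is a separable $G$-algebra which contains $B\otimes\K$ as an ideal. By exactness, $(B\otimes\K)\rtimes_\mu G$ is an ideal in $C\rtimes_\mu G$.

By~\eqref{eq:morita}, the non-degenerate representation $(\theta\otimes\id,V\otimes\tilde\lambda)$ is $\mu$-continuous. Hence its extension to $C$ is $\mu$-continuous, and so is the composite of this extension with $\Phi$. The isometry $W\otimes1$ identifies $(\pi\otimes\id,U\otimes\tilde\lambda)$ with a subrepresentation of this composite. A second use of~\eqref{eq:morita} finishes the proof.
\end{proof}

\subsection{The factorisation and the formula}

\begin{lemma}\label{lem:factor}
Let $A$ be a separable $G$-algebra. Consider a cyclic representation of $(A\otimes D)\rtimes G$ on $H$, and let $\pi$, $\rho$ and $U$ be the associated representations of $A$, $D$ and $G$. There is an admissible measure $m$ on $X$ with the following property. The space $H$ is the closed span of $(\pi,U)$-invariant subspaces, on each of which $(\pi,U)$ is induced from $(\theta|_B,\kappa)$ along a separable equivariant correspondence, for some $B$ as in Proposition~\ref{prop:exact}.
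\end{lemma}
\begin{proof}
Let $M=\rho(D)''$. It commutes with $\pi(A)$, and $G$ acts on it by $\operatorname{Ad}U$. This action is norm continuous on the predual. Let $\zeta$ be a cyclic unit vector and $(g_n)_{n\geq1}$ a dense sequence in $G$. Then $x\mapsto\sum_n2^{-n}\inpro{U_{g_n}\zeta}{xU_{g_n}\zeta}$ is a faithful normal state on $M$. Let $m$ be the corresponding measure on $X$. Then $M\cong L^\infty(X,m)$ equivariantly, and $m$ is admissible.

Let $\mathbf E$ be the space of bounded $M$-linear maps $T\colon L^2(X,m)\to H$ for which $g\cdot T=U_gT\kappa_g^*$ is a norm continuous function of $g$. It is invariant under $G$ and under left multiplication by $\pi(A)$. For $T,T'\in\mathbf E$ the operator $T^*T'$ commutes with $L^\infty(X,m)$. Hence it belongs to $L^\infty(X,m)$, and its translates vary continuously in norm.

We claim that the ranges of the maps in $\mathbf E$ span a dense subspace of $H$. Let $\eta\in H$, and let $k\in L^1(X,m)$ be the density of its vector functional on $M$. The vectors $\eta_n=1_{\{k\leq n\}}\eta$ converge to $\eta$. The map $x\mapsto x\eta_n$, $x\in M$, extends to a bounded $M$-linear map $T$ on $L^2(X,m)$ with $T1=\eta_n$. The strong integrals $\int\psi(g)\,g\cdot T\dd g$ with $\psi\in C_c(G)$ belong to $\mathbf E$. They tend strongly to $T$ when $\psi$ runs through an approximate identity. This proves the claim.

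Now fix $T\in\mathbf E$. Let $E_0$ be the closed span of the translates of $T$ and of $\pi(A)T$. It is separable and invariant under $G$ and $\pi(A)$. Let $B$ be the $\Cst$-algebra generated by $1$ and $E_0^*E_0$, and let $E$ be the closed span of $E_0B$. With the inner product $T_1^*T_2$, the space $E$ is a separable equivariant correspondence from $A$ to $B$. The map
\[
E\otimes_BL^2(X,m)\to H,\qquad T_1\otimes\xi\mapsto T_1\xi ,
\]
is an isometry which intertwines the induced representation with $(\pi,U)$. Its range contains the range of $T$.
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thm:formula}
Let $G$ be a second countable locally compact group, and let $\mu$ be an exact and Morita compatible crossed product functor for $G$. Then $\norm F_\ub\leq\norm F_\mu$ for every separable $G$-algebra $A$ and all $F\in C_c(G,A)$. Consequently,
\[
A\rtimes_\E G=A\rtimes_\ub G\subseteq\bigl(A\otimes C_\ub(G)\bigr)\rtimes G .
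\]
\end{theorem}
\begin{proof}
The norm $\norm F_\ub$ is the supremum of $\norm{(\pi\rtimes U)(F)}$ over the pairs $(\pi,U)$ in Lemma~\ref{lem:factor}. By Propositions~\ref{prop:exact} and~\ref{prop:induce}, the kernel of $A\rtimes G\to A\rtimes_\mu G$ annihilates each of the subspaces in that lemma. So it annihilates $H$, that is, $(\pi,U)$ is $\mu$-continuous. The last assertion follows from Lemma~\ref{lem:ub}.
\end{proof}

\begin{remark}
The proof applies $\mu$ only to separable algebras. Hence it does not matter whether functors are defined on all $G$-algebras or only on the separable ones.
\end{remark}

\section{The group algebra}

For a countable discrete group $G$, Theorem~\ref{thm:formula} says that $\Cst_\E(G)$ is the image of $\Cst(G)$ in $\ell^\infty(G)\rtimes G$. Thus we look for a covariant representation of $\ell^\infty(G)$ whose unitary part is not weakly contained in $\lambda$.

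\subsection{The group and the element}

Take graphs $\Theta_n$ labelled by a set $S_0$ as in~\ref{it:osajda}, and choose signs on their edges as in~\ref{it:mss}. Put $S=S_0\times\{1,-1\}$ and add the sign of each edge to its label. The new labelling refines the old one, so it still satisfies~\ref{it:osajda}. There is now a function $\varepsilon\colon S^\pm\to\{1,-1\}$ with $\varepsilon(s^{-1})=\varepsilon(s)$ such that an edge labelled $s$ has the sign $\varepsilon(s)$. We use $\varepsilon$ to give signs to all edges of the Cayley graph of the resulting group $\Gamma$. Then every copy of $\Theta_n$ carries the signs of~\ref{it:mss}.

\begin{definition}
Let $N=\bigoplus_\Gamma\Z$ and $\Lambda=\Z\wr\Gamma=N\rtimes\Gamma$. Let $t$ be the generator of the summand of $N$ at the identity.
\end{definition}

The group $\Lambda$ is generated by $S$ and $t$, and it is torsion-free by~\ref{it:embed}.

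For the $d$-element subsets $J\subseteq S^\pm$, choose continuous functions $b_J\colon\T\to[0,1]$ with disjoint supports, and points $z_J$ with $b_J(z_J)=1$. Put $w_s=\sum_{J\ni s}b_J$. Then $0\leq w_s\leq1$, and at each point at most $d$ of the functions $w_s$ are non-zero. Moreover, $w_s(z_J)$ is $1$ for $s\in J$ and $0$ otherwise. Define the self-adjoint element
\begin{equation}\label{eq:a}
a=\sum_{s\in S^\pm}\varepsilon(s)\,w_s(u_t)\,u_s\,w_{s^{-1}}(u_t)\in\Cst(\Lambda).
\end{equation}

\subsection{The regular representation}

\begin{lemma}\label{lem:decompose}
The edges of the Cayley graph of $\Gamma$ can be divided into two sets $E_0$ and $E_1$ with the following properties.
\begin{enumerate}[label=\roman*)]
\item The edges in $E_0$ can be oriented so that at most one leaves each vertex.
\item There are pairwise disjoint sets of vertices $V_C\subseteq C$, indexed by the copies $C$, such that each edge in $E_1$ lies in some copy $C$ and has both ends in $V_C$.
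\end{enumerate}
\end{lemma}
\begin{proof}
All relators have even length, so the word lengths of the two ends of an edge differ by exactly one. Orient each edge towards the identity. Call a vertex \emph{branching} if at least two edges leave it. Let $E_1$ consist of the edges leaving branching vertices, and let $E_0$ be the rest. Then (i) holds.

Put $p_n=\lceil\gamma_n/6\rceil$. We say that a geodesic \emph{ends in} a copy $C$ of $\Theta_n$ if its last $p_n$ edges lie in $C$. A geodesic ends in at most one copy. Indeed, if it ends in copies of $\Theta_n$ and $\Theta_k$ with $p_n\leq p_k$, then its last $p_n$ edges lie in both. By~\ref{it:osajda}, $k=n$ and the two embeddings agree at a vertex, so they are equal. Let $V_C$ be the set of $g$ such that every geodesic from the identity to $g$ ends in $C$. These sets are disjoint.

Let $\alpha$ and $\beta$ be geodesics from the identity to $g$ with different last edges. Apply~\ref{it:bigon} to their parts after their last common vertex before $g$. We get a face $\Pi$ whose boundary consists of terminal segments $\alpha'$ of $\alpha$ and $\beta'$ of $\beta$, together with an arc, possibly trivial, of length less than $|\partial\Pi|/6$. Being geodesics, $\alpha'$ and $\beta'$ have length at most $|\partial\Pi|/2$. So both are longer than $|\partial\Pi|/3$. The boundary of $\Pi$ lies in a copy $C$ of some $\Theta_n$, and $|\partial\Pi|/3\geq\gamma_n/3\geq p_n+1$. Thus the last $p_n+1$ edges of both $\alpha$ and $\beta$ lie in $C$.

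Let $g$ be branching. For each geodesic to $g$ there is another one with a different last edge, and two geodesics with the same last edge can be compared with a common third one. Hence there is a single copy $C$, of $\Theta_n$ say, which contains the last $p_n+1$ edges of every geodesic to $g$. In particular, $g\in V_C$. If an edge leads from $g$ to $g'$, then every geodesic to $g'$ extends along this edge to a geodesic to $g$. So the edge lies in $C$, and $g'\in V_C$. This proves (ii).
\end{proof}

\begin{proposition}\label{prop:small}
In $\Cst_\red(\Lambda)$ we have $a\leq d/2+3\sqrt d<82$.
\end{proposition}
\begin{proof}
For $x\in\T^\Gamma$ define a representation $\pi_x$ of $\Lambda$ on $\ell^2(\Gamma)$ by
\[
(\pi_x(t)\xi)(g)=x(g)\xi(g),\qquad(\pi_x(h)\xi)(g)=\xi(gh)\quad(h\in\Gamma).
\]
These are the representations induced from the characters of $N$, and the regular representation of $\Lambda$ is their direct integral. So it is enough to estimate $\pi_x(a)$.

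For the edge $e$ from $g$ to $gs$, put $\varepsilon_e=\varepsilon(s)$ and $\omega_e=w_s(x(g))\,w_{s^{-1}}(x(gs))$. These numbers do not depend on the orientation of $e$. We have $0\leq\omega_e\leq1$, and at most $d$ edges at each vertex have $\omega_e\neq0$. The matrix of $\pi_x(a)$ is real, so it suffices to consider real, finitely supported vectors $\xi$. Denoting the ends of $e$ by $e^+$ and $e^-$,
\[
\inpro{\xi}{\pi_x(a)\xi}=\sum_e2\varepsilon_e\omega_e\,\xi(e^+)\xi(e^-),
\]
where each unoriented edge is counted once.

For $e\in E_0$, oriented from $e^+$ to $e^-$, we use
\[
2|\xi(e^+)\xi(e^-)|\leq\sqrt d\,\xi(e^+)^2+\xi(e^-)^2/\sqrt d .
\]
Among the edges of $E_0$ with $\omega_e\neq0$, a vertex occurs at most once as $e^+$ and at most $d$ times as $e^-$. So $E_0$ contributes at most $2\sqrt d\,\norm\xi^2$.

For $E_1$, let $\xi_C$ be $\xi$ multiplied by the characteristic function of $V_C$. For real $y$ we have $2\omega_ey\leq y+|y|$, and the right-hand side is non-negative. Hence $E_1$ contributes at most
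\[
\sum_C\sum_{e\in C}\bigl(\varepsilon_e\,\xi_C(e^+)\xi_C(e^-)+|\xi_C(e^+)\xi_C(e^-)|\bigr)
\leq\sum_C\Bigl(\sqrt{d-1}+\frac d2\Bigr)\norm{\xi_C}^2 .
\]
Here we used~\ref{it:mss} for the first term and $d$-regularity for the second. Since the sets $V_C$ are disjoint, $\sum_C\norm{\xi_C}^2\leq\norm\xi^2$. Adding the two contributions gives the result.
\end{proof}

\subsection{Cancelling the signs}

Let $\Lambda$ act on $\ell^\infty(\Gamma)$ through its quotient $\Gamma$, by $(hf)(g)=f(gh)$.

\begin{proposition}\label{prop:large}
There are a unital covariant representation $(\rho,V)$ of $(\ell^\infty(\Gamma),\Lambda)$ and a unit vector $\xi$ with $\inpro{\xi}{V(a)\xi}=d$.
\end{proposition}
\begin{proof}
Fix a copy $C_n$ of each $\Theta_n$, and for $g\in\Gamma$ choose a nearest vertex $\phi_n(g)\in C_n$. For $v,v'\in C_n$ let $\sigma_n(v,v')$ be the product of the signs along a chosen geodesic of $C_n$ from $v$ to $v'$. A closed path in $C_n$ of length less than $\gamma_n$ passes through each edge an even number of times. Therefore
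\begin{equation}\label{eq:cocycle}
\sigma_n(v,v')\,\sigma_n(v',v'')=\sigma_n(v,v'')
\end{equation}
whenever the mutual distances of $v,v',v''$ are less than $\gamma_n/3$. By~\ref{it:embed}, these distances may be measured in $\Gamma$. For $h\in\Gamma$ define a unitary operator on $\ell^2(\Gamma)$ by
\[
(V_n(h)\eta)(g)=\sigma_n\bigl(\phi_n(g),\phi_n(gh)\bigr)\,\eta(gh).
\]

Form the ultrapower of the Hilbert space $\ell^2(\Gamma)$ along a free ultrafilter on $\mathbb N$. Consider the bounded sequences $(\eta_n)$ for which there is an $r$ such that each $\eta_n$ is supported within distance $r$ of $C_n$. Let $H$ be the closure of their classes. The sequence $(V_n(h))_n$ defines an isometry $V(h)$ of $H$, and $V(1)=1$.

Let $h,k\in\Gamma$, let $(\eta_n)$ be as above, and put $R=r+|h|+|k|$. If $\eta_n(ghk)\neq0$, then $g$, $gh$ and $ghk$ are within distance $R$ of $C_n$. So their images under $\phi_n$ have mutual distances at most $3R$. By~\eqref{eq:cocycle}, $V_n(h)V_n(k)\eta_n=V_n(hk)\eta_n$ as soon as $\gamma_n>9R$. Thus $V$ is a unitary representation of $\Gamma$ on $H$.

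The commutative $\Cst$-algebra $\prod_n\ell^\infty(\Gamma)$ acts on $H$ by multiplication, and conjugation by $V(h)$ acts on it as right translation by $h$. Let $\rho$ be the action of the constant sequences. For $g\in C_n$ let $J_n(g)$ be the set of labels of the $d$ edges of $C_n$ starting at $g$. Choose $x_n\in\T^\Gamma$ with $x_n(g)=z_{J_n(g)}$ for $g\in C_n$, and let $V(t)$ be multiplication by $(x_n)_n$. The conjugates of $V(t)$ under $V(\Gamma)$ commute with one another and with $\rho$. Hence $V$ extends to $\Lambda$, and $(\rho,V)$ is covariant.

Let $\xi$ be the class of the normalised characteristic functions of the sets $C_n$. Then $\inpro{\xi}{V(a)\xi}$ is the limit along the ultrafilter of
\[
\frac1{|C_n|}\sum_{g\in C_n}\ \sum_{s\,:\,gs\in C_n}\varepsilon(s)\,w_s(x_n(g))\,\sigma_n(g,gs)\,w_{s^{-1}}(x_n(gs)).
\]
A term with $s\notin J_n(g)$ vanishes. If $s\in J_n(g)$, then $gs\in C_n$, $s^{-1}\in J_n(gs)$ and $\sigma_n(g,gs)=\varepsilon(s)$, so the term equals $1$. Thus the expression is $d$ for every $n$.
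\end{proof}

This gives the second main result.

\begin{theorem}\label{thm:group}
Let $G$ be a countable group which contains the finitely generated torsion-free group $\Lambda=\Z\wr\Gamma$. For every exact and Morita compatible crossed product functor $\mu$ for $G$, the canonical map $\C\rtimes_\mu G\to\Cst_\red(G)$ is not injective. In particular, $\Cst_\E(G)\neq\Cst_\red(G)$.
\end{theorem}
\begin{proof}
Let $c$ be the norm of $a$ in $\Cst(\Lambda)$, and regard $b=a+c\geq0$ as an element of $\Cst(G)$. The restriction of the regular representation of $G$ to $\Lambda$ is a multiple of the regular representation of $\Lambda$. So $\norm b_\red<82+c$ by Proposition~\ref{prop:small}.

Choose an invariant mean on the abelian group $N$. For $f\in\ell^\infty(G)$ and $g\in\Gamma$, let $(Pf)(g)$ be the mean of the function $y\mapsto f(g^{-1}y)$ on $N$. Since $N$ is normal in $\Lambda$, this is a $\Lambda$-equivariant unital completely positive map $P\colon\ell^\infty(G)\to\ell^\infty(\Gamma)$. By Theorem~\ref{thm:formula}, the facts recalled after Lemma~\ref{lem:ub}, and Proposition~\ref{prop:large},
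\[
\norm b_\mu\geq\norm b_{\ell^\infty(G)\rtimes G}=\norm b_{\ell^\infty(G)\rtimes\Lambda}\geq\norm b_{\ell^\infty(\Gamma)\rtimes\Lambda}\geq102+c .
\]
Hence the canonical map is not isometric, and so it is not injective.
\end{proof}

\section{Examples}

\begin{example}[Exact groups]
If $G$ is exact, then the reduced crossed product is exact and Morita compatible. Theorem~\ref{thm:formula} then gives $A\rtimes_\ub G=A\rtimes_\red G$ for separable $A$. This agrees with the known fact that an exact group acts amenably on the spectrum of $C_\ub(G)$ (\cite{BCL,OS}).
\end{example}

\begin{example}[The smallest exact functor]
Complete $C_c(G,A)$ using those covariant representations $(\pi,U)$ for which $U$ is weakly contained in $\lambda$. This is the Brown--Guentner functor of the regular representation. It is exact, and its group algebra is $\Cst_\red(G)$; see \cite[Appendix A]{BGW}. So the smallest exact crossed product functor also has the group algebra $\Cst_\red(G)$. For $G$ as in Theorem~\ref{thm:group}, this functor is therefore not Morita compatible, and it differs from $\rtimes_\E$ already on $\C$.
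\end{example}

\begin{example}[Unital coefficients and the injective crossed product]
Let $G$ be countable and discrete, and let $A$ be a unital $G$-algebra with a state $\omega$. The map which sends $x\in A$ to the function $g\mapsto\omega(g^{-1}x)$ is an equivariant unital completely positive map into $\ell^\infty(G)$. Hence
\[
\norm y_{A\rtimes G}\geq\norm y_{\ell^\infty(G)\rtimes G}=\norm y_\E\qquad(y\in\Cst(G)).
\]
The infimum of the left-hand side over all $A$ is the norm of the group algebra $\Cst_{\mathrm{inj}}(G)$ of the maximal injective crossed product (\cite{BEW3}). Thus $\Cst_{\mathrm{inj}}(G)=\Cst_\E(G)$.

If $G$ contains $\Lambda$, it follows that $\Cst_{\mathrm{inj}}(G)\neq\Cst_\red(G)$. It also follows that $A\rtimes G\neq A\rtimes_\red G$ for every non-zero unital $G$-algebra $A$. The single element $b$ from the proof of Theorem~\ref{thm:group} detects the difference for all $A$.
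\end{example}

\begin{example}[Finitely presented groups]
The graphs in~\ref{it:lps} can be chosen recursively, and then so can the labelling (\cite[Remark 2.8]{Osajda}). The signs are found by a finite search. So $\Gamma$ can be taken to be recursively presented. The same is then true of $\Lambda$, whose additional relations say that $t$ commutes with its conjugates under $\Gamma$. By Higman's theorem (\cite{Higman}), $\Lambda$ embeds in a finitely presented group $G$. For this group $\Cst_\E(G)\neq\Cst_\red(G)$.
\end{example}

\end{document}
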